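\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{para}[thm]{}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\gm}{{\mathbb G}_m}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\ord}{{\rm ord}}
\newcommand{\la}{\lambda}
\newcommand{\step}[1]{\smallskip\noindent{\bf Step #1}. }

\title{On surface maps whose degrees grow\\ at the minimal rate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

Let $M$ be an integer $2\times 2$ matrix with eigenvalues $2\pm i$, acting on
the torus $\gm^2$ by $x\mapsto x^M$. This map has topological degree $5$, and
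the degree of its $n$-th iterate is comparable to $5^{n/2}$, as it would be for
a polarized endomorphism of a projective surface. Yet it is not birationally
conjugate to such an endomorphism \cite{F03}. We show that maps of this kind
and their finite quotients are the only complex surface maps which behave in
this way without preserving a fibration.

In general, let $f$ be a dominant rational self-map of a complex projective
surface, of topological degree $\la_2>1$. The sequence $\deg f^n$ grows at least
like $\la_2^{n/2}$, so its exponential rate $\la_1$ satisfies
$\la_1^2\geq\la_2$. The map is called {\em resonant} if equality holds. Our
first result, Theorem \ref{main}, describes all maps with
$\deg f^n=O(\la_2^{n/2})$. Such a map preserves a fibration, or is birationally
conjugate to an endomorphism of a normal projective surface, or is a finite
quotient of a monomial map as above. The second, Theorem \ref{affine}, describes
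all resonant endomorphisms of normal affine surfaces, with no hypothesis on the
growth. It proves, over $\C$, a conjecture stated by Abboud in the introduction
of \cite{Ab}.

When $\la_1^2>\la_2$, the degree growth is governed by a spectral gap
\cite{BFJ,DaF}, and on affine surfaces by an eigenvaluation \cite{Ab}; see also
\cite{AX}. In the resonant case there is no gap. Hu \cite{Hu} bounds
$\deg f^n/\la_1^n$ by a polynomial in $n$, but classifications were known, to
our knowledge, only for special classes of maps: birational maps \cite{DiF},
monomial maps \cite{F03}, and polynomial maps of the plane \cite{FJ11}. The last
of these, and the local counterpart for germs on surface singularities due to
Gignac and Ruggiero \cite{GR}, are the results closest to ours. We do not treat
positive characteristic, nor resonant maps with $\deg f^n/\la_1^n$ unbounded
which are not endomorphisms of an affine surface.

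The main obstacle is that $f$ may have no periodic valuation. Chatzidakis and
Hrushovski \cite{CH} met the same obstacle when studying finite equivariant
covers of tori. They replaced periodic valuations by recurrent ones. Ramification
data are locally constant on the space of valuations, so a close return must
reproduce them exactly, and this yields an eigenvector. We apply their idea to
the cover $f^n$ itself. Recurrent valuations at infinity always exist, and they
turn out to be totally ramified. If the boundary is a tree, a close return forces
such a valuation to be periodic, and this lets us complete the surface.
Otherwise $f$ preserves a logarithmic $2$-form, and the Galois closures of its
iterates lead to a torus. The use of these Galois closures is borrowed from
Nakayama and Zhang \cite{NZ}.

A general rational map does not come with a boundary, and we must first
construct one. We attach to each divisor a weight, summable over the exceptional
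divisors, which cannot decrease along orbits. It follows that $f$ preserves a
set of divisors differing by a finite set from the set of curves of a model. For
birational maps, the link between such sets and regularization is due to Cantat
and de Cornulier \cite{CC}.

Section 1 fixes the notation and lists the results we quote. The boundary is
constructed in section 2. Section 3 gathers the lemmas on valuations, and the two
theorems are proved in section 4.

\section{Notation and known results}

\para{\bf Conventions}.\label{conv}
Throughout, $X$ is a smooth projective complex surface with function field $K$,
$H$ is very ample on $X$, and $f$ is a dominant rational self-map of $X$ {\bf of
topological degree $\la^2$, with $\la>1$}. We put $\deg f^n=H\cdot f^{n*}H$, and
say that $f$ has {\em minimal growth} if $\deg f^n=O(\la^n)$. This does not
depend on $X$ or $H$. We say that $f$ {\em preserves a fibration} if
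$f^*K_0\subseteq K_0$ for some subfield $K_0$ of transcendence degree $1$ over
$\C$. This happens for instance when the Albanese image of $X$ is a curve.

A {\em model} is a smooth projective surface with function field $K$. A {\em
divisor of $K$} is an irreducible curve $E$ on some model, identified with the
valuation $\ord_E$. It is {\em exceptional} if it is not a curve of $X$.
Valuations are real valued and trivial on $\C$. We put
$$f_*v=v\circ f^*,\qquad gv=\la^{-1}f_*v .$$
For a divisor $E'$ we have $f_*\ord_{E'}=a\,\ord_E$ for some divisor $E=f(E')$.
Let $b$ be the degree of $E'\to E$. Then
\begin{equation}\label{ab}
\sum_{f(E')=E}ab=\la^2 .
\end{equation}
The same formula holds for the ramification indices and residue degrees above
any valuation, as there is no defect in residue characteristic $0$. A set $S$ of
divisors is {\em totally invariant} if $f^{-1}(S)=S$. For finite $S$ it suffices
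that $f^{-1}(S)\subseteq S$. A divisor is {\em $g$-periodic} if
$g^m\ord_E=\ord_E$ for some $m\geq1$.

We call $f$ a {\em torus quotient} if $K=\C(T)^\Gamma$, where $\Gamma$ is a
finite group of automorphisms of the variety $T=\gm^2$, and $f$ is induced by a
map $F(x)=c\,x^M$ of $T$. It is {\em irrational} if $M$ has non-real eigenvalues
$\zeta,\bar\zeta$ and $\zeta/\bar\zeta$ is not a root of unity.

\para{\bf The Picard--Manin space}.\label{PM}
The facts below are from \cite{BFJ}. A {\em class} $\alpha$ is a family of real
numerical classes $\alpha_Y$, one on each model, compatible with push-forward. It
is {\em Cartier} if it is pulled back from one model, and {\em nef} if all
$\alpha_Y$ are nef. We write $\alpha=\alpha_X-\sum_p m_p(\alpha)e_p$, where $p$
runs over the points of $X$ and their infinitely near points, and $e_p$ is the
total transform of the exceptional curve of $p$. The classes with
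$\sum m_p^2<\infty$ form a Hilbert space $\cL$, with intersection form
$$\alpha\cdot\beta=\alpha_X\cdot\beta_X-\sum_p m_p(\alpha)m_p(\beta).$$
The orthogonal complement of a class of positive square is negative definite
(the Hodge index theorem). Nef classes lie in $\cL$ and have all $m_p\geq 0$.
Those with $\alpha\cdot H\leq c$ form a compact set for the topology of
convergence on each model.

The operators $U=\la^{-1}f^*$ and $U^*=\la^{-1}f_*$ are continuous for that
topology. They preserve $\cL$, nef classes and Cartier classes, they are adjoint,
and $U$ preserves the intersection form. Since $\alpha-UU^*\alpha$ is orthogonal
to the image of $U$,
\begin{equation}\label{sq}
(U^*\alpha)^2\geq\alpha^2,\quad\hbox{with equality if and only if }\alpha=UU^*\alpha .
\end{equation}
If $f$ is resonant, there is a non-zero nef class $\theta$ with $U\theta=\theta$.
If $U$ fixes a class $\theta$ with $\theta^2>0$, then $U$ is an isometry, with
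adjoint $U^*$, for the Hilbert product
\begin{equation}\label{hilb}
\langle\alpha,\beta\rangle=2(\alpha\cdot\theta)(\beta\cdot\theta)/\theta^2-\alpha\cdot\beta ,
\end{equation}
and so $f$ has minimal growth.

We identify an $\R$-divisor $P$ on a model with its pull-backs to higher models,
so that $v(P)$ makes sense for any valuation $v$. Then $v(f^*P)=f_*v(P)$. The
push-forward $f_*P$ is the norm of $P$, and $u(f_*P)=\sum n_iv_i(P)$, where the
$v_i$ are the valuations with $f_*v_i=u$ and $n_i>0$ are the local degrees.

\para{\bf Valuations centred on a curve}.\label{val}
See \cite{FJ04}. A valuation of $K$ which is not divisorial has residue field
$\C$. It has rational rank $1$ or $2$, and in the second case it is monomial at a
point of some model. Two valuations which are not proportional have disjoint
centres on some model.

Let $C$ be a connected curve with simple normal crossings (SNC) on a model. At a
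crossing point, with local equations $z_1,z_2$ for the two components, the
monomial valuations $v_{s,t}$ with $v_{s,t}(z_1)=s$, $v_{s,t}(z_2)=t$ form an {\em
edge}. Up to scaling, the edges and the components of $C$ form the dual graph of
$C$.

Suppose that this graph is a tree. Let $E$ be a divisor centred on $C$, let $C'$
be the preimage of $C$ on an SNC model containing $E$, and let $x\in E$. Let $B$
be the connected component of $\overline{C'\setminus E}\cup\{x\}$ containing $x$.
The valuations centred on $B$ form the {\em branch} at $E$ in the direction $x$.
A branch is defined by a condition $v(P)>0$, with $P$ supported over $C$. Up to
scaling, the valuations centred on $C$ form a real tree. Its branch points are
divisorial, and any two of its points are separated by a divisor.

By the Perron--Frobenius theorem, a connected curve is not negative definite if
and only if it is the support of an effective nef $\R$-divisor.

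\para{\bf Differential forms}.\label{forms}
For a rational $2$-form $\omega$ put $A_\omega(E)=1+\ord_E\omega$. Then
$A_{f^*\omega}(E')=aA_\omega(f(E'))$. Let $D$ be an SNC divisor on a model $Y$
with $q(Y)=0$. The residue map $H^0(Y,K_Y+D)\to H^0(D,\omega_D)$ is onto, and its
target is zero exactly when every connected component of $D$ is a tree of
rational curves.

\begin{fact}\label{sing}
\begin{enumerate}
\item {\rm(\cite{Wa}, \cite[Theorem B]{F10})} A normal surface singularity with a
finite self-map of degree $>1$ is log canonical. If the self-map ramifies along a
curve, it is a quotient singularity.
\item A finite image of a quotient singularity is a quotient singularity.
Quotient singularities are rational, and so are log canonical singularities whose
exceptional divisor is a tree of rational curves.
\item {\rm\cite{Ar}} Contracting curves in the smooth locus of a normal
projective surface to rational singularities gives a projective surface.
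\item {\rm\cite{Ka}} The quasi-Albanese map of a smooth quasi-projective variety
of logarithmic Kodaira dimension $0$ is dominant, with irreducible general
fibres.
\item {\rm\cite[Introduction]{Ab}} Let $X_0$ be a normal complex affine surface
with a non-constant unit. Then all dominant endomorphisms of $X_0$ are
automorphisms, or they all preserve a fibration, or $X_0\simeq\gm^2$.
\end{enumerate}
\end{fact}

\section{Divisors under a map of minimal growth}

Our aim here is to turn a map of minimal growth into a finite endomorphism of a
possibly non-compact surface. {\bf Up to and including Proposition \ref{inv},
$f$ has minimal growth.}

\begin{lem}\label{theta}
There is a nef class $\theta$ with $U\theta=U^*\theta=\theta$, $\theta^2>0$ and
$\sum_p m_p(\theta)<\infty$.
\end{lem}

\begin{proof}
The nef classes $\eta_n=U^{*n}H$ have bounded degree. By \eqref{sq} we have
$\eta_n^2\geq H^2$, hence $\eta_n\cdot\eta_m\geq H^2$ for all $n,m$. Let $\theta$
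be a cluster point of the averages $\frac1N\sum_{n<N}\eta_n$. Then
$U^*\theta=\theta$, and $\theta_Y^2\geq H^2$ on every model, so $\theta^2>0$. By
\eqref{sq}, $U\theta=\theta$.

Given a model $Y$ dominating $X$, resolve $f^n$ by morphisms $\pi:W\to X$ and
$\varphi:W\to Y$. As $K_W-\varphi^*K_Y$ is effective and $\pi^*H$ is nef,
$$\la^nK_Y\cdot(\eta_n)_Y=\varphi^*K_Y\cdot\pi^*H\leq K_W\cdot\pi^*H=K_X\cdot H .$$
Hence $K_Y\cdot\theta_Y\leq0$. But
$K_Y\cdot\theta_Y=K_X\cdot\theta_X+\sum m_p(\theta)$, the sum being over the
points blown up in $Y$. So these sums are bounded.
\end{proof}

\para{\bf Lengths}.
We fix this $\theta$ and write $m_p=m_p(\theta)$. For a nef class $\alpha$ and a
divisor $E$, the number $\alpha_Y\cdot E$ decreases as the model $Y$ containing
$E$ grows. Its limit $\ell_\alpha(E)\geq0$ is upper semicontinuous in $\alpha$.
Put $\ell=\ell_\theta$. If $\alpha$ is nef and Cartier, the projection formula
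gives, for $f(E')=E$,
\begin{equation}\label{proj}
\ell_{U\alpha}(E')=\frac b\la\,\ell_\alpha(E),\qquad
\ell_{U^*\alpha}(E)\geq\sum_{f(E')=E}\frac a\la\,\ell_\alpha(E').
\end{equation}
For exceptional $E$, let $k(E)=\sum_p\ord_E(e_p)$, summed over the points blown
up to obtain $E$. This is the coefficient of $E$ in $K_{Y/X}$.

\begin{lem}\label{length}
\begin{enumerate}
\item If $f(E')=E$, then $\ell(E')=(b/\la)\,\ell(E)$.
\item All but finitely many curves $N$ of $X$ have $\ell(N)>0$.
\item The sum of $k(E)\ell(E)$ over all exceptional $E$ is finite.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Apply \eqref{proj} to $\alpha=\theta_Y$ and let $Y$ grow. Semicontinuity
gives $\ell(E')\geq(b/\la)\ell(E)$ and $\ell(E)\geq\sum(a/\la)\ell(E')$. By
\eqref{ab}, these are all equalities.

(2) Put $\varepsilon=\theta^2/(4\,\theta\cdot H)$. Choose $Y$ so that the $m_p$
of the points not blown up in $Y$ have sum $<\varepsilon$. As
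$\theta_Y^2\geq\theta^2>2\varepsilon\,\theta_Y\cdot H$, the class
$\theta_Y-\varepsilon H$ is big, by Siu's inequality. So
$\theta_Y\cdot N\geq\varepsilon H\cdot N$ for all but finitely many $N$. The
multiplicity of $N$ at any point, proper or infinitely near, is at most
$H\cdot N$. Hence $\ell(N)>\theta_Y\cdot N-\varepsilon H\cdot N$.

(3) On any model $Y$ dominating $X$,
$\sum_Ek(E)\,\theta_Y\cdot E=\theta_Y\cdot K_{Y/X}\leq\sum_pm_p$.
\end{proof}

\para{\bf Weights}.
Let $s(E)$ be the supremum of $\ell_\alpha(E)$ over the nef Cartier classes
$\alpha$ with $\alpha\cdot\theta\leq1$. These classes have bounded degree,
because $\theta^2>0$, so $0<s(E)<\infty$. The {\em weight} of $E$ is
$w(E)=\ell(E)/s(E)$.

\begin{lem}\label{weight}
\begin{enumerate}
\item $w(f(E))\geq w(E)$, and $\sum_{f(E')=E}w(E')\geq w(E)$.
\item The sum of $w(E)$ over all exceptional $E$ is finite.
\end{enumerate}
\end{lem}

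\begin{proof}
(1) Let $f(E')=E$. Both $U$ and $U^*$ preserve the pairing with $\theta$, so
\eqref{proj} gives $s(E')\geq(b/\la)s(E)$ and $s(E)\geq(a/\la)s(E')$. With Lemma
\ref{length}(1), we get
$$w(E)\geq w(E')\geq\frac{ab}{\la^2}\,w(E).$$
Now use \eqref{ab}.

(2) Let $Z=-\sum_p\ord_E(e_p)e_p$, summed over the points blown up to obtain $E$.
Then $Z\cdot E=1$, and $Z$ is orthogonal to the other exceptional curves. For the
strict transform of a curve $N$ of $X$ we have $Z\cdot N\geq-k(E)\,H\cdot N$. So
$\alpha=H+Z/k(E)$ is nef. Since $\ell_\alpha(E)=1/k(E)$ and
$\alpha\cdot\theta\leq H\cdot\theta$, we obtain
$w(E)\leq(H\cdot\theta)\,k(E)\ell(E)$. Apply Lemma \ref{length}(3).
\end{proof}

\begin{prop}\label{inv}
There are a model $Y$ and an SNC divisor $D$ on $Y$ such that the set $\cN$ of
curves of $Y$ not contained in $D$ is totally invariant, and $\ell>0$ on $\cN$.
\end{prop}

\begin{proof}
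The set $\cN_0$ of divisors with $\ell>0$ is totally invariant, and contains all
but finitely many curves of $X$ (Lemma \ref{length}). Let $S$ be the set of its
exceptional members. Let $O\subseteq S$ consist of those lying in the forward
orbit of a curve of $X$.

Each element of $O$ is in the forward orbit of one of the finitely many curves
$N$ contracted by $f$, with $w(N)>0$. Along this orbit the weight is at least
$w(N)$. By Lemma \ref{weight}(2), $O$ is finite.

Let $E\in S\setminus O$. All the sets $f^{-n}(E)$ are contained in
$S\setminus O$, and each has total weight at least $w(E)$. So they cannot be
pairwise disjoint, and $E$ is periodic. Thus $S\setminus O$ consists of periodic
divisors and contains their preimages. It is therefore totally invariant.

The set $\cN=\cN_0\setminus(S\setminus O)$ is totally invariant. It consists of
$O$ and of all but finitely many curves of $X$. Take a sufficiently high model
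$Y$ containing $O$, and let $D$ be the union of its curves not in $\cN$.
\end{proof}

\begin{lem}\label{finite}
Let $D$ be an SNC divisor on a model $Y$, and assume that the set $\cN$ of curves
of $Y$ not in $D$ is totally invariant. Let $V$ be the normal analytic surface
obtained by contracting the negative definite connected components of $D$ and
deleting the others.
\begin{enumerate}
\item $f$ induces a finite surjective morphism $V\to V$.
\item If $C$ is a deleted component, there is $m\geq 1$ such that a valuation $v$
is centred on $C$ if and only if $f^m_*v$ is.
\item The singular points of $V$ which are not quotient singularities form a
totally invariant set. They are log canonical, and lie on no ramification curve
of an iterate of $f$.
\end{enumerate}
\end{lem}

\begin{proof}
Resolve $f$ by $\pi,\varphi:W\to Y$. Let $D_W$ be the union of the curves of $W$
not in $\cN$. By total invariance, $D_W$ is the union of $\varphi^{-1}(D)$ and of
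the curves contracted by $\varphi$; the same holds for $\pi$. A connected
component of $D_W$ is negative definite exactly when $\varphi$ maps it to a point
or into a negative definite component of $D$. Indeed, in that case it is
contracted by a generically finite map, and otherwise it supports the pull-back
of a nef divisor. Again the same holds for $\pi$.

So $\pi$ identifies the surface built from $(W,D_W)$ with $V$, and $\varphi$
induces a proper surjective map $V\to V$ with finite fibres. The deleted
components of $D_W$ correspond bijectively to those of $D$ under $\pi$. They map
onto them, hence bijectively, under $\varphi$. This proves (1) and (2). The
finite set in (3) contains its preimage by Fact \ref{sing}(2), so it is totally
invariant. Apply Fact \ref{sing}(1) to an iterate of $f$.
\end{proof}

\section{Lemmas on valuations at infinity}

\para{\bf Setting}.\label{setting}
In this section $C$ is a connected SNC curve on a model $Y$, and $G$ is an
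effective nef $\R$-divisor with support $C$. We assume:
\begin{itemize}
\item[(a)] if $f_*v$ is centred on $C$, then so is $v$;
\item[(b)] $f$ has minimal growth, or $G^2>0$.
\end{itemize}
Let $\Lambda$ be the space of $\R$-divisors, on all models dominating $Y$, which
are supported over $C$. By (a), $U\Lambda\subseteq\Lambda$, and $v(UP)=gv(P)$ for
$P\in\Lambda$.

\begin{lem}\label{pole}
\begin{enumerate}
\item There is $c>0$ such that $\sum_{E\subseteq C}(g^n\ord_E)(G)\geq c$ for all
$n$.
\item A non-zero $2$-form $\omega$ with $f^*\omega\in\C^*\omega$ is not
holomorphic in a neighbourhood of $C$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) If $f$ has minimal growth, take $\alpha=\theta$; then
$\alpha\cdot U^nG=\theta\cdot G>0$. Otherwise take $\alpha=G$; then
$\alpha\cdot U^nG\geq G^2>0$ by the Hodge index theorem. As both classes are nef,
$$\alpha\cdot U^nG\leq\alpha_Y\cdot(U^nG)_Y
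=\sum_{E\subseteq C}(g^n\ord_E)(G)\;\alpha_Y\cdot E .$$

(2) Suppose it is. Then $A_\omega(E')\geq\ord_{E'}(C)\geq c'\ord_{E'}(G)$ for
every divisor $E'$ centred on $C$, with $c'>0$. By \ref{forms}, each component
$E$ of $C$ satisfies $A_\omega(E)\geq c'\la^n(g^n\ord_E)(G)$ for all $n$. This
contradicts (1).
\end{proof}

\para{\bf Bounded valuations}.\label{bounded}
For the rest of the section we also assume:
\begin{itemize}
\item[(c)] no non-zero divisor supported on $C$ is numerically trivial.
\end{itemize}
Then $\Lambda$ embeds in $\cL$. Let $\bar\Lambda$ be its closure. Let $[\ ,\ ]$
be the product \eqref{hilb} if $f$ has minimal growth, and the intersection form
otherwise. By (b), it is non-degenerate on $\bar\Lambda$. Call a valuation $v$
{\em bounded} if there is $Z_v\in\bar\Lambda$ with $v(P)=[Z_v,P]$ for all
$P\in\Lambda$. If $v$ is centred on $C$ it is determined by $Z_v$; if not,
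$Z_v=0$.

Divisorial valuations are bounded. So are the points $v_{s,t}$ of an edge. Indeed,
the centres $p$ of $v_{s,t}$ above the crossing point, that point included,
satisfy $\sum v_{s,t}(e_p)^2=st$. This also shows that $Z_{v_{s,t}}$ is locally
bounded in $(s,t)$, and hence weakly continuous.

Let $U^\dagger$ be the adjoint of $U|_{\bar\Lambda}$. Then
$Z_{gv}=U^\dagger Z_v$. If $f$ has minimal growth, $U^\dagger$ does not increase
$[Z,Z]$. Otherwise it does not decrease it, as in \eqref{sq}. In both cases
\begin{equation}\label{eq}
[U^\dagger Z,U^\dagger Z]=[Z,Z]\quad\hbox{implies}\quad Z=UU^\dagger Z .
\end{equation}

\begin{lem}\label{closed}
A non-zero weak limit $Z$ of classes $Z_{v_i}$ is of the form $Z_v$.
\end{lem}

\begin{proof}
The space of semivaluations on $Y$ (its Berkovich space over the trivially valued
field $\C$) is compact. A cluster point $v$ of the $v_i$ satisfies
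$v(P)=[Z,P]$ on $\Lambda$. So $v$ is centred on $C$, and is not supported on a
point or a component of $C$. If it were supported on another curve, it would take
one and the same positive value on infinitely many $e_p$. This is impossible, as
$Z\in\cL$. So $v$ is a valuation of $K$.
\end{proof}

\begin{lem}\label{unique}
Let $u,v$ be bounded valuations centred on $C$, with $Z_v=UZ_u$. Then $gv=u$, and
$v$ is the only valuation with this property. In particular, a bounded valuation
centred on $C$ and fixed by $g$ is its own only preimage.
\end{lem}

\begin{proof}
We have $Z_{gv}=U^\dagger UZ_u=Z_u$. Suppose that $gv'=u$ with $v'\neq v$. Choose
a model on which $f$ induces a morphism to $Y$, and on which $v$ and $v'$ have
disjoint centres. Let $P$ be the centre of $v'$ if it is a curve, and the
exceptional curve of its blow-up otherwise. Then $v(P)=0<v'(P)$. As $f$ maps $P$
into $C$, both $P$ and $f_*P$ lie in $\Lambda$. But
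$$v(P)=[UZ_u,P]=[Z_u,U^*P]=u(U^*P),$$
which is positive by the last formula of \ref{PM}. The final assertion follows
from \eqref{eq}.
\end{proof}

\begin{lem}\label{fixed}
Assume that $\la$ is an integer. Let $v$ be bounded, centred on $C$ and fixed by
$g$. Then $v$ is divisorial, or it lies in the interior of an edge, on some
model, all of whose points are fixed by $g$.
\end{lem}

\begin{proof}
Suppose that $v$ is not divisorial, and let $\Gamma_v$ be its value group. Its
residue field is $\C$, so Lemma \ref{unique} and \eqref{ab} give
$[\Gamma_v:\la\Gamma_v]=\la^2$. Hence $\Gamma_v$ has rational rank $2$, and $v$
is monomial in local coordinates $z_1,z_2$ at a point $q$ of some model.

Each $f^*z_i/z_i^\la$ has value $0$, hence a residue in $\C^*$. It keeps value
$0$ for the monomial valuations $v'$ close to $v$, and $f_*v'$ is still centred
at $q$. So $f_*v'(z_i)=\la v'(z_i)$. When these two values are $\Q$-linearly
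independent, they force $f_*v'=\la v'$. By continuity, $gv'=v'$ for all $v'$
close to $v$. Finitely many blow-ups of crossing points now give the edge.
\end{proof}

\noindent{\bf For the remainder of this section, $f$ has minimal growth.} A
bounded valuation $v$ centred on $C$ is {\em recurrent} if $Z_{g^{n_j}v}\to Z_v$
weakly for some $n_j\to\infty$. The next two lemmas play the role of the
recurrence argument of \cite{CH}.

\begin{lem}\label{rec}
There is a recurrent valuation $v$. The classes $Z_{g^nv}$ all have the same
norm, and $g^nv$ is the only preimage of $g^{n+m}v$ under $g^m$.
\end{lem}

\begin{proof}
Let $\Omega$ be the weak closure of the union of the $U^\dagger$-orbits of the
classes $Z_{\ord_E}$, for $E\subseteq C$. It is compact and metrizable, and
$U^\dagger$ acts continuously on it. By the Krylov--Bogolyubov construction, a
cluster point of the averages of the Dirac masses along these orbits is an
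invariant measure. By Lemma \ref{pole}(1), the function $Z\mapsto[Z,G]$ has
positive integral for this measure. So Poincar\'e's theorem provides a non-zero
recurrent point, which is a $Z_v$ by Lemma \ref{closed}.

The norm is weakly lower semicontinuous and does not increase along the orbit. It
is therefore constant on the orbit. Apply \eqref{eq} and Lemma \ref{unique} to
$f^m$.
\end{proof}

\begin{lem}\label{tree}
If $C$ is a tree of rational curves, some divisor centred on $C$ is $g$-periodic.
\end{lem}

\begin{proof}
Let $v$ be recurrent and put $v_n=g^nv$. By Lemma \ref{fixed}, applied to an even
iterate of $f$, it suffices to show that $v$ is periodic. Suppose it is not. Then
no two $v_n$ are proportional, since the $Z_{v_n}$ have equal norms.

\smallskip\noindent
{\bf Claim}. Let $u_1,\dots,u_r$ be among the $v_n$, and let $m\geq1$. Let $E$ be
a divisor such that each $g^mu_i$ lies in a branch at $E$, and at least two
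branches occur. Then $E$ has a unique preimage $E'$ under $f^m$. The map
$E'\to E$ is totally ramified over the directions which occur. Moreover, $u_i$
and $u_j$ lie in the same branch at $E'$ if and only if $g^mu_i$ and $g^mu_j$ lie
in the same branch at $E$.

\smallskip
Take an SNC model $Y'$ containing $E$, and a morphism $\varphi:W\to Y'$ resolving
$f^m$, where the preimage $C_W$ of $C$ is SNC and contains all preimages of $E$.
Let $B\subset Y'$ be the connected set defining the branch of $g^mu_i$. By (a),
$\varphi^{-1}(B)$ lies in the tree $C_W$.

The finite part of the Stein factorization of $\varphi$ is open. So each
connected component of $\varphi^{-1}(B)$ maps onto $B$, and contains the centre
of a preimage of $g^mu_i$. By Lemma \ref{rec}, $\varphi^{-1}(B)$ is connected.

Distinct branches thus give disjoint connected subsets of $C_W$, and each of them
meets each preimage of $E$. As $C_W$ contains no loop, there is a single preimage
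$E'$, and each of these subsets meets it in a single point. This proves the
claim.

\smallskip
Suppose first that three of the $v_n$, say $u_1,u_2,u_3$, lie in three different
branches at a divisor $E$. Branches are weakly open. By recurrence, there is
$m\geq1$ such that each $g^mu_i$ is in the same branch as $u_i$. The divisor $E'$
of the claim separates $u_1,u_2,u_3$ from one another, so $E'=E$. The self-map of
the rational curve $E$ has three totally ramified points, so its degree is $1$.
By \eqref{ab}, $g^m\ord_E=\la^m\ord_E$. This is absurd, since $U^\dagger$ does
not increase norms.

Hence the $v_n$ lie on an arc of the tree, and are linearly ordered. Suppose that
$gu_2$ is between $gu_1$ and $gu_3$. Apply the claim, with $m=1$, to a divisor
between $gu_1$ and $gu_2$, and to one between $gu_2$ and $gu_3$. It shows that
neither $u_1$ nor $u_3$ is the middle point of $u_1,u_2,u_3$. So $g$ is monotone
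on the orbit, and the sequence $(v_{2n})$ is strictly monotone. A divisor between
$v_0$ and $v_2$ then separates $v_0$ from all later $v_{2n}$. But $v$ is
recurrent for $g$, hence for $g^2$, a contradiction.
\end{proof}

\begin{prop}\label{fill}
Assume that some divisor $E_1$ centred on $C$ is $g$-periodic. Then, after
blowing up, there is a finite set $\cE$ of $g$-periodic components of $C$ such
that the union of the other components is negative definite. The $f$-orbit of
each member of $\cE$ is totally invariant.
\end{prop}

\begin{proof}
Replacing $f$ by an iterate, we assume that $\la$ is an integer and that $g$
fixes $E_1$. If $g$ fixes a divisor $E$ centred on $C$, then $E$ is its own only
preimage by Lemma \ref{unique}, and $f$ induces a self-map $f_E$ of $E$ of degree
$\la\geq2$. This gives the last assertion. Recall that the finite subsets of $E$
which contain their preimage under $f_E$ lie in a largest one. It has at most two
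points, and $f_E$ is totally ramified at them. We call these points {\em
special}. Replacing $f$ by $f^2$, we assume that the special points of $E_1$ are
fixed.

\step1 Definition of $\cE$.

Blow up so that $E_1$ is a component of $C$. Consider an edge, at a crossing
point $q$. The conditions that $f_*v$ be centred at $q$ and that
$v(f^*z_i)=\la v(z_i)$ are piecewise linear, with rational coefficients. As in
Lemma \ref{fixed}, they imply $gv=v$ when $v$ has rational rank $2$. So the fixed
points of $g$ on the edge form a finite union of closed intervals, possibly
reduced to points, with rational endpoints.

After blowing up crossing points, the fixed locus of $g$ in the dual graph is a
subgraph. Let $\Sigma$ be its connected component containing $E_1$, and let $\cE$
be the set of vertices of $\Sigma$.

\step2 The special points of each $E\in\cE$ are fixed.

If $E\neq E_1$, some edge of $\Sigma$ leaves $E$, at a point $y$. Let $z_2$ be a
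local equation of the other component through $y$. For small $t$ we have
$v_{1,t}(f^*z_2)=\la t$. This says that $f_E$ fixes $y$ with local degree $\la$.
So $y$ is special, and the other special point, if any, is fixed too.

\step3 If $x\in E\in\cE$ is special and lies on another component of $C$, then
the edge at $x$ belongs to $\Sigma$.

Let $z_1$ be a local equation of $E$, and $z_2$ one of the other component. For
$t/s$ small, $f_*v_{s,t}$ is centred at $x$. It takes the values $\la s+ct$ and
$\la t$ on $z_1$ and $z_2$, for some integer $c$. Hence
$$gv_{s,t}=v_{s+ct/\la,\,t}.$$
By \eqref{eq}, $UZ_{\ord_E}=Z_{\ord_E}$. So the function
$N(v)=[Z_v,Z_{\ord_E}]$ is $g$-invariant. By weak continuity, $N(v_{s,t})/s$
tends to $N(\ord_E)>0$ as $s\to\infty$. If $c\neq0$, then $N$ takes the same
value at all the points $v_{s+n|c|t/\la,\,t}$, $n\geq0$, which is impossible. So
$c=0$, and the edge is fixed near $E$. It is then fixed entirely, by Step 1.

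\step4 Conclusion.

Let $C^-$ be the union of the components of $C$ not in $\cE$. Call a connected
component of $C^-$ {\em bad} if it is not negative definite. For $E\in\cE$, let
$P_E$ be the finite set of points of $E$ lying on bad components.

Let $x\in P_E$ lie on the bad component $B$, and let $G_B$ be a nef divisor with
support $B$. Then $f^*G_B$ is nef and effective. By (a) it is supported over $C$,
and it contains no member of $\cE$. It passes through every $x'\in f_E^{-1}(x)$.
The connected component of its support through $x'$ is not negative definite, and
so maps into a bad component. Hence $x'\in P_E$.

Thus all points of $P_E$ are special. By Step 3, the other component of $C$
through such a point belongs to $\cE$. So $P_E$ is empty. Since $C$ is connected,
there is no bad component.
\end{proof}

\section{The main results}

\para Before the proofs, let us follow the example of the introduction through
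the constructions. Toric nef classes correspond to plane convex bodies, and
$\theta$ corresponds to the ellipse preserved by $M/\la$. The toric divisors have
length $0$, so $V$ is the torus and $D$ is a cycle of rational curves. The
monomial valuations form a plane, on which $g$ is an irrational rotation. All of
them are recurrent and none is periodic, so Lemma \ref{tree} fails for cycles.
However, a cycle is the polar divisor of a logarithmic form, here
$dx\wedge dy/xy$. The next proposition recovers the torus from this form.

\begin{prop}\label{log}
Assume that $f$ has minimal growth and preserves no fibration. Let $(Y,D)$ be as
in Proposition \ref{inv}, and $V$ as in Lemma \ref{finite}. If
$H^0(Y,K_Y+D)\neq0$, then either $V$ is projective with quotient singularities,
or $f$ is a torus quotient.
\end{prop}

\begin{proof}
Let $V^\circ$ be $V$ minus its non-quotient singular points. By Fact
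\ref{sing}(3) it is quasi-projective, and by Lemma \ref{finite} $f$ is a finite
endomorphism of it. If it is compact we are in the first case, so we assume it is
not. Its {\em ends} are the connected components of $D$ which were removed or
contracted to removed points.

\step1 The space $\Omega_m=H^0(Y,m(K_Y+D))$ has dimension $1$ for all $m\geq1$,
and $f$ is unramified in codimension $1$ on $V$.

The space $\Omega_m$ consists of the $m$-canonical forms which are regular along
$\cN$ and have at most logarithmic poles along every divisor. So $f^*$ acts
injectively on it. If $\dim\Omega_m\geq2$, triangulating $f^*$ gives a
non-constant ratio $h$ of two forms with $f^*h=c_1h+c_2$. Then $f$ preserves a
fibration.

So $\Omega_1=\C\omega$ and $f^*\omega\in\C^*\omega$. Let $Z$ be the divisor of
$\omega$ on $V$, and $R$ the ramification divisor of $f$ on $V$. Then
$Z=f^*Z+R$. Extend $\ell$ linearly. By Lemma \ref{length}(1) and \eqref{ab},
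$\ell(Z)=\la\ell(Z)+\ell(R)$. As $\ell>0$ on $\cN$, we get $Z=R=0$.

\step2 The form $\omega$ has a pole on each end.

For an end which is not negative definite, apply Lemma \ref{pole}(2) to an
iterate of $f$. For a contracted end, $\omega$ generates $K_V$ near the singular
point. Without a pole this point would be a Du Val singularity, hence a quotient
singularity.

\step3 Smooth covers.

Let $L_n$ be the Galois closure of $K$ over $f^{n*}K$, and $V_n$ the
normalization of $V^\circ$ in $L_n\supseteq K$. The cover $V_n\to V^\circ$ is
Galois and unramified in codimension $1$. Extend $f^*$ to an automorphism
$\sigma$ of $K^{alg}$. Then $L_n\subseteq L_{n+1}$ and
$\sigma L_n\subseteq L_{n+1}$. This gives two finite morphisms $V_{n+1}\to V_n$,
one over the identity and one over $f$.

The local degree of $f^n$ above a point of $V^\circ$ is at most the order of the
local fundamental group of that point. So, for large $n$, each of the finitely
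many singular points has a smooth preimage under $f^n$. By purity of the branch
locus, and since $L_n/f^{n*}K$ is Galois, $V_n$ is then smooth. From now on $n$
is large.

The orbifold Euler characteristic is multiplicative under finite covers
unramified in codimension $1$. Applied to $f$, this shows that it vanishes for
$V^\circ$. Hence $e(V_n)=0$.

Let $h\omega^m$ be a logarithmic $m$-canonical form on $V_n$. The $j$-th
coefficient of the characteristic polynomial of $h$ over $K$ lies in
$\omega^{-mj}\Omega_{mj}=\C$. So $h$ is constant, and all logarithmic plurigenera
of $V_n$ equal $1$.

\step4 $b_1(V_n)>0$.

Suppose not, and let $(Y_n,D_n)$ be an SNC completion of $V_n$. Then
$b_1(Y_n)=0$. Each connected component of $D_n$ maps onto an end of $V^\circ$. By
Step 2 and \ref{forms}, $\omega$ has a pole along it, and so a non-zero residue
on it. The residue map is onto and $h^0(K_{Y_n}+D_n)=1$. Hence $D_n$ is
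connected. It follows that $H^3(V_n,\Q)=H_1(Y_n,D_n;\Q)=0$. Thus
$e(V_n)=1+b_2(V_n)>0$, which contradicts Step 3.

\step5 Conclusion.

By Step 4 and Fact \ref{sing}(4), the quasi-Albanese variety $A_n$ of $V_n$ has
dimension $1$ or $2$, and $V_n\to A_n$ is birational in the second case. The
dimension is non-decreasing in $n$. So, for large $n$, both maps
$V_{n+1}\to V_n$ induce isogenies up to translation.

Suppose that $A_n$ is a curve, or an extension of an elliptic curve by $\gm$. We
then get a canonical map from $V_n$ to a curve. It is compatible with the Galois
action and with both maps $V_{n+1}\to V_n$. So it descends to a fibration
preserved by $f$, which is excluded. Nor is $A_n$ an abelian surface, since then
$\omega$ would be holomorphic.

So $A_n\simeq\gm^2$ and $L_n=\C(A_n)$. The group $\Gamma_n={\rm Gal}(L_n/K)$ acts
on $A_n$. Let $T$ be the quotient of $A_n$ by the translations in $\Gamma_n$. An
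element of $\Gamma_{n+1}$ is a translation if and only if its image in $\Gamma_n$
is, so $T$ does not depend on $n$. Let $h:A_{n+1}\to A_n$ be the map lying over
$f$. For $\gamma\in\Gamma_{n+1}$ there is $\gamma'\in\Gamma_n$ with
$h\gamma=\gamma'h$, and $\gamma'$ is a translation when $\gamma$ is. Hence $h$
descends to a self-map of $T$, which induces $f$.
\end{proof}

\begin{lem}\label{torus}
Let $f$ be a torus quotient of minimal growth which is not irrational. Then a
power of $M$ is scalar, and $f$ extends to an endomorphism of a projective
completion of $T/\Gamma$ with quotient singularities.
\end{lem}

\begin{proof}
We have $|\det M|=\la^2$ and $\|M^n\|=O(\la^n)$. So $M/\la$ is conjugate to an
orthogonal matrix, which has finite order by assumption. It normalizes the group
of linear parts of $\Gamma$. Together they generate a finite group permuting the
rational rays. Choose a complete fan invariant under this group. Both $F$ and
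$\Gamma$ extend to the corresponding projective toric surface. Take the quotient
by $\Gamma$.
\end{proof}

\begin{thm}\label{main}
Let $f$ be a dominant rational self-map of a complex projective surface, of
topological degree $\la^2>1$, with $\deg f^n=O(\la^n)$. Then at least one of the
following holds.
\begin{enumerate}
\item $f$ preserves a fibration.
\item $f$ is birationally conjugate to a finite endomorphism of a normal
projective surface, which carries an ample $\R$-divisor $L$ with
$f^*L\equiv\la L$.
\item $f$ is an irrational torus quotient.
\end{enumerate}
Conversely, the maps in {\rm(2)} and {\rm(3)} satisfy $\deg f^n=O(\la^n)$.
\end{thm}

\begin{proof}
The converse is clear. Note also that in (2) the existence of $L$ is automatic.
Indeed, $U$ preserves the nef cone of the surface and the norm \eqref{hilb}. So
the closure of its powers is a compact group preserving the nef cone, over which
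we can average an ample class.

Assume that $f$ preserves no fibration, and take $(Y,D)$ as in Proposition
\ref{inv}. If $H^0(Y,K_Y+D)\neq0$, we conclude by Proposition \ref{log} and Lemma
\ref{torus}. So suppose that $H^0(Y,K_Y+D)=0$.

\step1 Each connected component of $D$ is a tree of rational curves, and no
non-zero divisor supported on $D$ is numerically trivial.

The Albanese image of $Y$ is not a curve. It is not a surface either, since
$p_g(Y)=0$. So $q(Y)=0$, and the first assertion follows from \ref{forms}. If the
second one failed, $Y\setminus D$ would have a non-constant unit. The group of
units is stable under $f^*$, because $\cN$ is totally invariant. Two algebraically
independent units $u_1,u_2$ would give a non-zero section
$d\log u_1\wedge d\log u_2$ of $K_Y+D$. So the units would generate a field of
transcendence degree $1$, stable under $f^*$, which is excluded.

\step2 Filling in the boundary.

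Let $C$ be a connected component of $D$ which is not negative definite. By Lemma
\ref{finite}(2) and Step 1, section 3 applies to $C$ and an iterate of $f$. Lemma
\ref{tree} and Proposition \ref{fill} give a finite set $\cE_C$.

Add to $\cN$ the $f$-orbits of the members of all the sets $\cE_C$. We obtain a
totally invariant set $\cN'$. On a suitable model, the curves not in $\cN'$ form
a negative definite SNC divisor $D'$, whose connected components are trees of
rational curves.

By Lemma \ref{finite}, $f$ is a finite endomorphism of the compact surface
obtained by contracting $D'$, and the singularities of this surface are log
canonical. By Fact \ref{sing}(2) they are rational, and by Fact \ref{sing}(3) the
surface is projective. We are in case (2).
\end{proof}

\begin{thm}\label{affine}
Let $X_0$ be a normal complex affine surface, and $f$ a dominant endomorphism of
$X_0$ with $\la_1^2=\la_2>1$. Then at least one of the following holds.
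\begin{enumerate}
\item $f$ preserves a fibration.
\item $f$ extends to an endomorphism of a normal projective completion of $X_0$
with at most quotient singularities at infinity.
\item $X_0\simeq\gm^2/\Gamma$, and $f$ is an irrational torus quotient for this
presentation.
\end{enumerate}
In cases {\rm(2)} and {\rm(3)}, $f$ is finite and $\deg f^n$ is comparable to
$\la_1^n$.
\end{thm}

\begin{proof}
Assume that $f$ preserves no fibration. Let $Y$ be a resolution of a completion
of $X_0$ whose curve at infinity $C$ is SNC. As $X_0$ is affine, $C$ is connected
and is the support of a nef divisor $G$ with $G^2>0$. Conditions (a) and (b) of
\ref{setting} hold.

\step1 We may assume that $q(Y)=0$ and that (c) holds.

By Lemma \ref{pole}(2), $f^*$ has no eigenvector in $H^0(Y,K_Y)$, so $p_g(Y)=0$.
As in the previous proof, $q(Y)=0$. If (c) fails, $X_0$ has a non-constant unit,
and $X_0\simeq\gm^2$ by Fact \ref{sing}(5). Then $f(x)=c\,x^M$, and both
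eigenvalues of $M$ have modulus $\la$. If $M$ is not diagonalizable, $f$
preserves a fibration. Otherwise $f$ has minimal growth, and (2) or (3) holds by
Lemma \ref{torus}.

\step2 $f$ has minimal growth.

Suppose not. By \ref{PM} there is a nef class $\theta$ with $U\theta=\theta$,
$\theta^2=0$ and $\theta\cdot G=1$. Since $G^\perp$ is negative definite, the
following holds for any sequence $x_n$ in $\cL$:
$$x_n\cdot G=1,\quad x_n\cdot\theta\to0,\quad\liminf x_n^2\geq0
\quad\Longrightarrow\quad x_n\to\theta .\eqno{(*)}$$
The numbers $\delta_n=G\cdot U^nG$ are unbounded. Along a subsequence with
$\delta_n\to\infty$, $(*)$ gives $U^nG/\delta_n\to\theta$. So
$\theta\in\bar\Lambda$.

Along a further subsequence, some component $E_0$ of $C$ satisfies
$(g^n\ord_{E_0})(G)\geq c\,\delta_n$, with $c>0$. Let $v_n$ be the multiple of
$g^n\ord_{E_0}$ with $v_n(G)=1$. The operator $U^\dagger$ preserves the pairing
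with $\theta$ and does not decrease squares. So $(*)$ gives $Z_{v_n}\to\theta$.
By Lemma \ref{closed}, $\theta=Z_v$ for some valuation $v$, and $gv=v$. We apply
Lemma \ref{fixed} to $f^2$.

Suppose that $v$ is interior to an edge fixed by $g^2$, on a model $Y'$, with
endpoints $E',E''$. Then $\theta_{Y'}$ is a linear combination of $Z_{\ord_{E'}}$
and $Z_{\ord_{E''}}$, so it is fixed by $U^2$, by \eqref{eq}. As $v$ is centred
at a point of $Y'$, we have $\theta\neq\theta_{Y'}$, whence
$\theta_{Y'}^2>\theta^2=0$. By \ref{PM}, $f$ has minimal growth, a contradiction.

So $v$ is a multiple of some $\ord_E$. Then $\theta$ is a multiple of a nef
$\Q$-divisor $P$ on a model $Y'$, with $P^2=0$ and $P\cdot E=1$. Resolve $f$ by
$\pi,\varphi:W\to Y'$, and write $K_W=\varphi^*K_{Y'}+R$. Then $R\geq(\la-1)E$.
Intersecting with $\pi^*P$ gives
$$K_{Y'}\cdot P=\la\,K_{Y'}\cdot P+R\cdot\pi^*P .$$
Hence $K_{Y'}\cdot P<0$. By Riemann--Roch, a multiple of $P$ moves. Its moving
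part is numerically proportional to $P$, and defines a fibration. This fibration
is preserved by $f$, since $f^*P\equiv\la P$. This is again a contradiction.

\step3 If some divisor centred on $C$ is $g$-periodic, then (2) holds.

Take $\cE$ as in Proposition \ref{fill}. After enlarging $Y$ and $\cE$, we may
assume that $\cE$ is totally invariant. Add to $G$ the divisor supported on the
other components of $C$ which makes the sum $L$ orthogonal to them. This
correction is effective, so $L$ has support $C$, and $L^2>0$. For $P\in\Lambda$,
$$L\cdot P=\sum_{E\in\cE}(L\cdot E)\,\ord_E(P).$$
If $g^m$ fixes each member of $\cE$, it follows that
$L\cdot U^mL=L^2=(U^mL)^2$. By the Hodge index theorem and (c), $U^mL=L$. So a
valuation is centred on $C$ if and only if its image under $f^m_*$ is. Hence
$f^m$, and therefore $f$, is a finite endomorphism of $X_0$.

The curves of $X_0$ and the members of $\cE$ now form a totally invariant set.
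Lemma \ref{finite} extends $f$ to the compact surface obtained from $X_0\cup C$
by contracting the components of $C$ not in $\cE$. Each point at infinity of this
surface lies on a member of $\cE$, along which $f^m$ ramifies. By Lemma
\ref{finite}(3), it is at worst a quotient singularity. The surface is projective
by Fact \ref{sing}(3).

\step4 If no divisor centred on $C$ is $g$-periodic, then (3) holds.

By Lemma \ref{tree}, $C$ is not a tree of rational curves, so
$H^0(Y,K_Y+C)\neq0$. Let $\cN$ be given by Proposition \ref{inv}. Its members
centred on $C$ form a finite set which contains its preimage. This set is totally
invariant, and we remove it from $\cN$. On a suitable model, $D$ then contains
the preimage of $C$. So $D$ is not negative definite, and $K+D$ has a non-zero
section on that model. By Proposition \ref{log}, $f$ is a torus quotient, induced
by $F:T\to T$.

The curves of $T$ along which some element of $\cO(X_0)$ has a pole form a finite
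set, which contains its preimage under $F$. As $F$ is \'etale, their sum $\Delta$
satisfies $F^*\Delta=\Delta$. But $F^*$ expands Newton polygons. Hence
$\Delta=0$, and $\cO(X_0)\subseteq\cO(T)$.

Fix a non-constant $h\in\cO(X_0)$. It has a pole along some toric divisor. If a
power of $M$ were scalar, this divisor would give a $g$-periodic divisor centred
on $C$. So, by Lemma \ref{torus}, the quotient is irrational.

Let $u$ be a divisorial valuation of $\C(T)$ which is not centred on $T$. Its
values on the two coordinates form a non-zero vector of $\R^2$, and the images of
this vector under the powers of $M$ have dense directions. So, for some $n$, the
Laurent polynomial $F^{n*}h\in\cO(X_0)$ has a unique monomial of least value, and
this value is negative. Hence $u$ is not centred on $X_0$. The morphism
$T\to X_0$ is therefore proper, and so finite. As $X_0$ is normal,
$\cO(X_0)=\cO(T)^\Gamma$.

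\smallskip
The last assertion of the theorem follows from Step 2 and the descriptions (2)
and (3).
\end{proof}

\para{\bf Problem}. Does every resonant rational self-map of a complex surface
with $\deg f^n/\la_1^n$ unbounded preserve a fibration?

\smallskip\noindent
Step 2 of the last proof gives a positive answer for endomorphisms of affine
surfaces. Together with Theorem \ref{main}, a positive answer in general would
complete the classification of resonant surface maps. Our weights do not apply
there, because $s(E)$ need not be finite when $\theta^2=0$.

\end{document}
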